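\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage{lmodern}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\rd{\mathrm{d}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\bu{\boldsymbol{u}}
\def\bU{\boldsymbol{U}}
\def\bv{\boldsymbol{v}}
\def\bw{\boldsymbol{w}}
\def\bW{\boldsymbol{W}}
\def\bx{\boldsymbol{x}}
\def\by{\boldsymbol{y}}
\def\bc{\boldsymbol{c}}
\def\bd{\boldsymbol{d}}
\def\bff{\boldsymbol{f}}
\def\bg{\boldsymbol{g}}
\def\bF{\boldsymbol{F}}
\def\bK{\boldsymbol{K}}
\def\be{\boldsymbol{e}}
\def\bnabla{\boldsymbol{\nabla}}
\def\bcdot{\boldsymbol{\cdot}}
\def\bwedge{\boldsymbol{\wedge}}
\def\bzero{\boldsymbol{0}}

\begin{document}

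\title{Stationary Navier-Stokes flows in the plane with arbitrary force
and arbitrarily small velocity at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every smooth force of compact support, the stationary incompressible
Navier-Stokes equations in $\R^2$ are shown to have solutions with finite
Dirichlet integral whose velocity at infinity is as small as one wishes. No
smallness, no symmetry and no condition on the mean of the force is assumed.
For general forces of non-zero mean, the velocity at infinity could so far be
controlled only when it is large. We prove that either some solution vanishes at
infinity, or every sufficiently small speed $\lambda>0$ is attained at infinity.
In the second case the solutions contain a Rankine vortex of radius about
$2/\lambda$, which is driven by the force and transmits it to infinity as a lift.
Whether the speed zero itself is always attained remains open.
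\end{abstract}
\textit{\small Keywords:}{\small{} Navier-Stokes equations, Stationary solutions,
Stokes paradox, Prandtl-Batchelor flows}\\
\textit{\small MSC class:}{\small{} 35Q30, 76D03, 76D05, 76D17}

\section{Introduction}

This paper concerns the existence of stationary flows of a viscous incompressible
fluid filling the plane,
\begin{equation}
-\Delta\bu+\bu\bcdot\bnabla\bu+\bnabla p=\bff\,,\qquad\bnabla\bcdot\bu=0\,,\qquad
\lim_{|\bx|\to\infty}\bu=\bu_\infty\,,\label{eq:ns}
\end{equation}
where $\bff\in C_c^\infty(\R^2)$. By a solution we always mean a smooth one with
$\bnabla\bu\in L^2(\R^2)$. The decisive quantity is the net force
\[
\bF=\int_{\R^2}\bff\,.
\]
The equations are invariant under rotations, and under the scaling
$\bu(\bx)\mapsto\kappa\bu(\kappa\bx)$, which multiplies $\bF$ and $\bu_\infty$ by
$\kappa$. \citet{GKR} proved that (\ref{eq:ns}) has a solution if
$\bF=\bu_\infty=\bzero$, and also if $|\bu_\infty|$ is large compared with a norm
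of $\bff$. They single out the removal of these restrictions as the key open
problem. For $\bF\neq\bzero$ and a fluid at rest or nearly at rest at infinity, no
existence result for general forces seems to be known, even for small ones.

We write $\bx^\perp=(-x_2,x_1)$. The result reads as follows.

\begin{thm}\label{thm:main}
Let $\bff\in C_c^\infty(\R^2)$ with $\bF\neq\bzero$, and let $\bc=\bF^\perp/|\bF|$.
At least one of the following statements is true.
\begin{enumerate}
\item[(i)] The problem (\ref{eq:ns}) with $\bu_\infty=\bzero$ has a solution, and
this solution satisfies $\int|\bnabla\bu|^2<\int\bff\bcdot\bu$.
\item[(ii)] For every sufficiently small $\lambda>0$ the problem (\ref{eq:ns}) has a
solution $\bu_\lambda$ for some $\bu_\infty$ with $|\bu_\infty|=\lambda$. As
$\lambda\to0$, one has $\bu_\infty/\lambda\to-\bc$ and
\begin{equation}
\bu_\lambda(2\bx/\lambda)\to\frac{|\bF|}{4\pi}\,
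\frac{(\bx-\bc)^\perp}{\max(1,|\bx-\bc|^2)}\label{eq:rankine}
\end{equation}
locally uniformly in $\R^2\setminus\{\bzero\}$.
\end{enumerate}
\end{thm}

Together with the known case $\bF=\bzero$, this gives an unconditional statement.

\begin{cor}\label{cor:main}
For every $\bff\in C_c^\infty(\R^2)$ and every $\delta>0$, the problem (\ref{eq:ns})
has a solution for some $\bu_\infty$ with $|\bu_\infty|<\delta$.
\end{cor}

\begin{rem}
The theorem falls short of solving (\ref{eq:ns}) for $\bu_\infty=\bzero$, and in
(ii) the direction of $\bu_\infty$ cannot be prescribed. The solution in (i)
would radiate energy to infinity through a fluid at rest. We know no example of
this, but cannot exclude it. If the energy equality holds for all solutions
vanishing at infinity, then (ii) holds.
\end{rem}

\begin{rem}
The constants in (ii) have a simple origin. Consider a Rankine vortex of radius $L$
and circulation $\Gamma$ whose edge passes through the origin, tangentially to
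$\bF$. The torque $|\bF|L$ about its center balances the viscous torque $2\Gamma$.
The speed on the edge is therefore $\Gamma/2\pi L=|\bF|/4\pi$, whatever the value of
$L$. The force itself is balanced by the lift $\Gamma|\bu_\infty|$, so that
$|\bu_\infty|=2/L$.
\end{rem}

The difficulty of retaining the condition at infinity in two dimensions goes back
to \citet{Leray}; see \citet[Chapter XII]{Galdi} and \citet{KR}. The perturbation
theory of \citet{FS} requires data that are small in terms of $|\bu_\infty|$. For
$\bu_\infty=\bzero$, solutions with a known decay have been obtained under
symmetry assumptions \citep{Yamazaki} and close to radial flows \citep{HW,MT}.
\citet{GWspiral} found exact spiral solutions decaying like $|\bx|^{-1}$, and
explained why these do not suffice to describe the general behavior at infinity,
even for $\bF=\bzero$. For $\bF\neq\bzero$ they predicted a jet decaying like
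$|\bx|^{-1/3}$ \citep{GWjet}. To connect a general force to such a jet, one would
have to control a flow that is not close to any explicit one. The solutions in (ii)
avoid the jet altogether. Near the force they see a uniform stream of velocity
$\bF/4\pi$, and we show that this stream is just fast enough to rule out a loss of
compactness, for forces of any size, unless (i) holds.

The closest earlier work is \citet{GKR}. We use their estimate of the mean velocity
on circles, recently refined by \citet{KZ}, and their way of measuring the energy
lost at infinity. The function $\gamma$ of Section~\ref{sec:compact} is due to
\citet{Amick}. That the vorticity becomes constant inside closed streamlines is the
principle of Prandtl and \citet{Batchelor}; see also \citet{RY}. Flows of this type
have been constructed by boundary layer expansions in a disk with a moving wall
\citep{FGLT,CFLZ}, whereas we use a degree argument and no expansion. Combining
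the Pohozaev identity with an isoperimetric inequality is an idea of \citet{Lions}
and \citet{KP}, applied to vortex patches by \citet{GPSY}. We also use truncations
as in \citet{BG} and the inequality of \citet{Nash}.

Section~\ref{sec:basic} collects identities and known results.
Section~\ref{sec:compact} proves the compactness of the solutions for which
$\bu_\infty$ is parallel to $\bF$ and not too small. In Section~\ref{sec:reduction}
we reduce Theorem~\ref{thm:main} to an a priori estimate for a problem in a disk,
which is proved in Section~\ref{sec:estimate}. We end with a discussion of the
solutions.

\section{Identities and known results}\label{sec:basic}

We denote by $B(\bx,r)$ the disk of center $\bx$ and radius $r$, and by
$\bar g(\bx,r)$ the mean of a function $g$ over its boundary. We abbreviate
$B_r=B(\bzero,r)$ and $\bar g(r)=\bar g(\bzero,r)$. Polar coordinates are
$(r,\theta)$. It is convenient to keep a viscosity $\eps$ and to consider
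\begin{equation}
-\eps\Delta\bu+\bu\bcdot\bnabla\bu+\bnabla p=\eps\bg\,,\qquad\bu=\bnabla^\perp\psi\,.
\label{eq:nse}
\end{equation}
The vorticity $\omega=\Delta\psi$ and the Bernoulli function $H=p+\frac12|\bu|^2$
satisfy
\begin{align}
\bnabla H&=\omega\bnabla\psi+\eps\bnabla^\perp\omega+\eps\bg\,,\label{eq:gradH}\\
\bu\bcdot\bnabla\omega-\eps\Delta\omega&=\eps\bnabla\bwedge\bg\,,\label{eq:vort}\\
\bu\bcdot\bnabla H-\eps\Delta H&=\eps\left(\bg\bcdot\bu-\omega^2
-\eps\bnabla\bcdot\bg\right).\label{eq:H}
\end{align}
Testing (\ref{eq:vort}) with $\chi^2\omega$, for a cutoff function $\chi$, gives
\begin{equation}
\|\bnabla(\chi\omega)\|_2^2\le C\int\omega^2\left(|\bnabla\chi|^2
+\eps^{-1}|\chi\,\bu\bcdot\bnabla\chi|\right)+C\|\chi\bg\|_2^2\,.\label{eq:cacc}
\end{equation}
The singular term is absent when $\chi$ is a function of $\psi$. Next,
$\Delta p=2\det\bnabla\bu+\eps\bnabla\bcdot\bg$, and the integral of
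$2\det\bnabla\bu$ over a disk equals $\int(\bu-\bar\bu)\bwedge\partial_\theta\bu\,\rd\theta$
on its boundary. Hence, in polar coordinates around any point $\bx$,
\begin{equation}
|\bar p(\bx,r_2)-\bar p(\bx,r_1)|\le\frac1{2\pi}\int_{r_1<r<r_2}
\left(\frac{|\bu-\bar\bu|\,|\partial_\theta\bu|}{r^2}+\frac{\eps|\bg|}{r}\right).
\label{eq:press}
\end{equation}
By Wirtinger's inequality the first term contributes at most
$\frac1{2\pi}\int_{r_1<r<r_2}|\bnabla\bu|^2$, as in \citet{GilW}. This also holds
for $H^1_{\mathrm{loc}}$ solutions of the Euler equations.

Let $\bK\omega=\frac{\bx^\perp}{2\pi|\bx|^2}*\omega$. For $\omega\in L^2$ of compact
support, symmetrization of the double integrals gives
\begin{equation}
\int\omega\,\bK\omega=\bzero\,,\qquad\int\omega\,\bx\bcdot\bK\omega=0\,,\qquad
\int\omega\,\bx^\perp\bcdot\bK\omega=\frac1{4\pi}\Bigl(\int\omega\Bigr)^2.\label{eq:sym}
\end{equation}

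We rely on the following published results. In (A)--(C) the viscosity is one.
\begin{enumerate}
\item[(A)] For a smooth solution of the first two equations in (\ref{eq:ns}) with
$\bnabla\bu\in L^2$, both $\bu$ and $p$ have uniform limits at infinity, and
$\omega\to0$ \citep{GilW,KPR19,KPR20}.
\item[(B)] If $\bu_\infty\neq\bzero$, then
$\int|\bnabla\bu|^2=\int\bff\bcdot(\bu-\bu_\infty)$. Moreover
$|\bu-\bu_\infty|\le C|\bx|^{-1/2}$ and
$|\omega|\le C|\bx|^{-1}\mathrm{e}^{-c(|\bu_\infty||\bx|-\bu_\infty\bcdot\bx)}$ for
large $|\bx|$ (\citealp{Sazonov,Clark}; \citealp[Chapter XII]{Galdi}). In particular
$\omega\psi\to0$ at infinity.
\item[(C)] If $\bu$ solves the unforced equations in $r_1\le|\bx|\le r_2$, with
Dirichlet integral $D$ there, then
$|\bar\bu(r_1)-\bar\bu(r_2)|\le C_*\bigl(1+\frac1{r_1m}\bigr)\sqrt D$, where
$m=\max_i|\bar\bu(r_i)|$ and $C_*$ is universal \citep{GKR}.
\item[(D)] If $-\Delta\tau=1$ in an open set of area $A$, with zero boundary values,
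then $\int\tau\le A^2/8\pi$ and $\sup\tau\le A/4\pi$ \citep{Talenti}.
\item[(E)] Let a compact map $T$ of a Hilbert space commute with an isometric action
of the circle. Its fixed point index on a bounded invariant open set, without fixed
points on the boundary, equals the index of its restriction to the subspace of
invariant vectors \citep{Rabier,IMV}.
\end{enumerate}

\begin{lem}\label{lem:osc}
In the setting of (C), let $r_1\ge1$, $r_2\le\infty$, $D\le C_0$ and
$C_0^{-1}\le|\bar\bu(r_2)|\le C_0$. Then $|\bu(\bx)-\bar\bu(r_2)|\le C\sqrt D$ for
$2r_1\le|\bx|\le r_2/2$, with $C=C(C_0)$. If the annulus is replaced by the disk
$B_{r_2}$ with $r_2\ge2$, the bound holds at $\bx=\bzero$.
\end{lem}

\begin{proof}
Let $d=|\bx|$. By (C) and the Poincar\'e inequality, $\bar\bu(d)$ and
$\bar\bu(\bx,d/2)$ are within $C\sqrt D$ of $\bar\bu(r_2)$. Apply (C) around $\bx$
with radii $1/2$ and $d/2$. If $D$ is small, $m$ is bounded below. If it is not,
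either $m\ge1$ or the two means differ by at most $2\le C\sqrt D$. In all cases
$\bar\bu(\bx,1/2)$ is within $C\sqrt D$ of $\bar\bu(r_2)$, and interior regularity in
$B(\bx,1)$ concludes. For a disk only the last two steps are needed.
\end{proof}

\section{Compactness in a stream parallel to the force}\label{sec:compact}

By rotation and scaling we assume from now on that $\bF=4\pi\be_2$. Let
$\bff$ be supported in $B_{r_0}$, with $r_0\ge1$. Consider a solution with force
$s\bff$, $0\le s\le1$, and $|\bu_\infty|\ge1$. By (C),
$|\bar\bu(r)-\bu_\infty|\le C\|\bnabla\bu\|_2$ for $r\ge r_0$. The energy equality
then gives $\|\bnabla\bu\|_2^2\le C\|\bnabla\bu\|_2$. Hence there is $\Sigma\ge1$,
depending only on $\bff$, such that
\begin{equation}
\|\bnabla\bu\|_2+\sup_{r\ge r_0}|\bar\bu(r)-\bu_\infty|\le\Sigma/2\,.\label{eq:Sigma}
\end{equation}
We introduce the path of parameters
\[
\mathcal P=\{(s,\sigma):s=1,\ 0\le\sigma\le\Sigma\}\cup
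\{(s,\sigma):0\le s\le1,\ \sigma=\Sigma\}\,,
\]
and the set $\mathcal K$ of all solutions with force $s\bff$ and
$\bu_\infty=(s+\sigma)\be_2$, for $(s,\sigma)\in\mathcal P$.

\begin{prop}\label{prop:compact}
If statement (i) of Theorem~\ref{thm:main} is false, then $\bu\to\bu_\infty$ at
infinity uniformly with respect to $\bu\in\mathcal K$.
\end{prop}

A sequence in $\mathcal K$ could lose energy to distant eddies, such as the vortex
pair of \citet{Sadovskii}. We show that these eddies would dissipate more than
$8\pi|\bu_\infty|^2$, while at most $8\pi|\bu_\infty|^2$ is available.

\subsection{The cost of eddies in a stream}

\begin{lem}\label{lem:euler}
There is $c_0>0$ with the following property. Let $\bv=\bnabla^\perp\Psi$ be a
bounded, non-constant solution of the stationary Euler equations in $\R^2$, with
$\bnabla\bv\in L^2$, vorticity $\omega$ and pressure $q$. Assume that
$H=q+\frac12|\bv|^2$ equals $\omega\Psi$, and that $\bar q(r)\to-\frac12U^2<0$ as
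$r\to\infty$. Then $\int|\bnabla\bv|^2\ge(8\pi+c_0)U^2$.
\end{lem}

\begin{proof}
We may take $U=1$. Let $D=\int|\bnabla\bv|^2=\int\omega^2$. Since
$\bnabla H=\omega\bnabla\Psi$, the function $\omega=H/\Psi$ is constant on each
component of $\{\Psi\neq0\}$. It vanishes almost everywhere on $\{\Psi=0\}$. We call
cells the components on which $\omega\ne0$, and denote their vorticities by $\omega_j$
and their areas by $A_j<\infty$.

We first show that the union $\mathcal C$ of the cells is bounded. By
(\ref{eq:press}) on $B(\bx,|\bx|/2)$ and the Poincar\'e inequality, $q\to-\frac12$
uniformly at infinity. As $r\to\infty$, the uniformly Lipschitz functions
$\Psi(r\,\cdot)/r$ have second derivatives tending to zero in $L^2$ away from the
origin. So they are uniformly close on $B_2$ to linear functions, which can be chosen
continuous in $r$. These have slope close to one, because $H=\omega\Psi$ tends to zero
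in the mean over $B_{2r}\setminus B_r$. The parts of $B_{2r}$ where the linear
function exceeds $1/10$ overlap for nearby $r$, and so do those where it is below
$-1/10$. They therefore lie in two components of $\{\Psi\neq0\}$ of infinite area,
which are not cells. On suitable circles of arbitrarily large radius, $\bv$ is
uniformly close to a constant. Such a circle carries exactly two zeros of $\Psi$ and
lies otherwise in these two components, so it meets no cell. A distant cell is thus
bounded and contains a critical point of $\Psi$, where $-H=-q\ge1/4$. By (D) it has
$\omega_j^2A_j\ge\pi$. This is impossible far enough from the origin.

Consequently $\bv=\bw+\bK\omega$ with a constant unit vector $\bw$, say $\bw=\be_1$.
Write $\Psi=\Psi_0+\Psi_1$, with $\Psi_0$ affine and $\Psi_1$ the logarithmic potential
of $\omega$. Let $A$ be the area of $\mathcal C$, and set
\[
P=-\int H=\int_{\mathcal C}|\bv|^2\,,\qquad m=\int_{\R^2\setminus\mathcal C}|\bv-\bw|^2\,.
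\]
From $\int\omega\bnabla\Psi=\int\bnabla H=\bzero$ and (\ref{eq:sym}) we get
$\int\omega=0$. From $\int\omega\,\bx\bcdot\bnabla\Psi=\int\bx\bcdot\bnabla H=2P$ and
(\ref{eq:sym}) we get $\int\omega\Psi_0=2P$. Hence
$\int|\bv-\bw|^2=-\int\omega\Psi_1=3P$. Since $\bv$ has zero mean on each cell,
$\int_{\mathcal C}|\bv-\bw|^2=P+A$. Therefore
\[
2P=A+m\,.
\]
On the other hand, the positive and the negative parts of $\omega$ have the same
integral, which is at most $\frac12\sqrt{DA}$. So (D) gives
\[
P\le\frac1{8\pi}\sum_j(\omega_jA_j)^2\le\frac{DA}{16\pi}\,,\qquad\text{whence}\qquad
D\ge8\pi\Bigl(1+\frac mA\Bigr).
\]

It remains to bound $m/A$ from below. For $\varphi\in H^1$ of compact support,
$\bv\bcdot\bnabla\varphi$ has zero integral over each cell and over $\R^2$. Hence
\[
\int_{\mathcal C}\partial_1\varphi=\int_{\R^2\setminus\mathcal C}(\bv-\bw)\bcdot
\bnabla\varphi\le\sqrt m\,\|\bnabla\varphi\|_2\,.
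\]
Let $h=-H\ge0$. By (D), $\|\bnabla h\|_2^2=\int\omega^2h\le D^2$. The integral of $h$
over any horizontal line is at most $\|\bnabla h\|_1\le\sqrt A\,D$. For $\ell>0$ choose
$\varphi=-\int_0^\ell(1-t/\ell)\,h(\cdot+t\be_1)\,\rd t$, so that
$\partial_1\varphi=h-\ell^{-1}\int_0^\ell h(\cdot+t\be_1)\,\rd t$. We obtain
\[
A/2\le P\le\bigl(\ell\sqrt m+\ell^{-1}A^{3/2}\bigr)D\,.
\]
Optimizing in $\ell$ gives $m/A\ge(4D)^{-4}$. Thus $D\ge8\pi(1+(4D)^{-4})$, which
proves the lemma.
\end{proof}

\subsection{The available energy}

Take a sequence $\bu_k\in\mathcal K$, with parameters tending to $(s,\sigma)$ and
limits at infinity $\bw_k\to\bw=(s+\sigma)\be_2$. By (\ref{eq:Sigma}) and
Lemma~\ref{lem:osc} it is uniformly bounded. Along a subsequence it converges in
$C^\infty_{\mathrm{loc}}$ to a solution $\bu$, with a limit $\bw_0$ at infinity, and
\[
D_*=\lim_k\int|\bnabla\bu_k|^2-\int|\bnabla\bu|^2
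=\lim_{N\to\infty}\lim_k\int_{|\bx|>N}|\bnabla\bu_k|^2
=\lim_{N\to\infty}\lim_k\int_{|\bx|>N}\omega_k^2
\]
exists. By Lemma~\ref{lem:osc}, Proposition~\ref{prop:compact} follows if $D_*=0$ for
every such sequence. We suppose that $D_*>0$.

The energy equality for $\bu_k$ gives
$\int|\bnabla\bu|^2+D_*=\int s\bff\bcdot(\bu-\bw)$. We claim that $\bw_0\neq\bzero$. If
$\sigma=\Sigma$, this follows from (\ref{eq:Sigma}). Otherwise $s=1$, and
$\bw_0=\bzero$ would give statement (i), because $\bF\bcdot\bw>0$. So (B) applies to
$\bu$. With $\bd=\bw_0-\bw$ we get
\begin{equation}
0<D_*=s\bF\bcdot\bd\le4\pi\,\bw\bcdot\bd\,.\label{eq:defect}
\end{equation}

Normalize $\psi_k(\bzero)=0$ and $H_k\to0$ at infinity. By (B),
$\gamma_k=H_k-\omega_k\psi_k$ also tends to zero at infinity. Outside $B_{r_0}$,
(\ref{eq:gradH}) gives $\bnabla\gamma_k=\bnabla^\perp\omega_k-\psi_k\bnabla\omega_k$,
that is
\[
\bnabla^\perp\omega_k=\frac{\bnabla\gamma_k-\psi_k\bnabla^\perp\gamma_k}{1+\psi_k^2}\,.
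\]
The divergence of the right-hand side vanishes, so $\gamma_k$ obeys the maximum
principle there. Moreover $\gamma_k$ has a zero on every circle $|\bx|=N>r_0$.
Indeed, suppose that $\gamma_k\ge2\delta>0$ on the circle, and let $\beta$ increase
from $0$ to $1$ on $[\delta,2\delta]$. Then
\[
0=\int_{|\bx|>N}\bnabla\beta(\gamma_k)\bcdot\bnabla^\perp\omega_k
=\int_{|\bx|>N}\frac{\beta'(\gamma_k)|\bnabla\gamma_k|^2}{1+\psi_k^2}>0\,,
\]
and the opposite sign is excluded in the same way.

It follows that the pressures converge locally along a subsequence, and that the
limit $\gamma$ has a zero on every large circle. By (A) and (B), $\gamma$ and $H$ then
tend to zero at infinity. The maximum principle yields
\begin{equation}
\lim_{N\to\infty}\limsup_k\sup_{|\bx|\ge N}\bigl(|\gamma_k|+|\omega_k|\bigr)=0\,.
\label{eq:gamma}
\end{equation}
The pressure at infinity is $-\frac12|\bw_k|^2$ for $\bu_k$, and $-\frac12|\bw_0|^2$
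for $\bu$. So (\ref{eq:press}) and (\ref{eq:defect}) give
\[
\bw\bcdot\bd+\tfrac12|\bd|^2=\tfrac12\bigl(|\bw_0|^2-|\bw|^2\bigr)
\le\frac{D_*}{2\pi}\le2\,\bw\bcdot\bd\,.
\]
Hence $|\bd|\le2|\bw|$, and
\begin{equation}
D_*\le8\pi|\bw|^2\,.\label{eq:budget}
\end{equation}

\subsection{Extraction of the eddies}

Let $t>0$ be small. The constants $C$ below do not depend on $t$ or $k$. Test
(\ref{eq:H}) with $\beta(H_k)$, where $\beta(0)=0$ and $\beta'$ is the indicator
function of $\delta<|H_k|<t$. This test function has compact support, and the
convective term drops out. As $\delta\to0$ we find
$\int_{|H_k|<t}|\bnabla H_k|^2\le Ct$. By (\ref{eq:cacc}),
$\int_{|\bx|>N}|\bnabla\omega_k|^2\le C/N$. Fix $N\ge1/t$ so large that
$|\gamma_k|\le t/4$ outside $B_N$ for large $k$, and define
\[
S_k=\{p_k>-\tfrac14|\bw|^2\}\,,\qquad E_k=\{|\bx|\ge N,\ |H_k|\ge t\}\,,\qquad
G_k=\R^2\setminus(B_N\cup S_k\cup E_k)\,.
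\]
On $G_k$ we have $|\bu_k|\ge\frac12|\bw|$, so (\ref{eq:gradH}) gives
\begin{equation}
\int_{G_k}\omega_k^2\le Ct\,.\label{eq:good}
\end{equation}
Let $a_k=\max_{E_k}|\psi_k|$, with $a_k=0$ if $E_k$ is empty, and let
$\ell_k=a_k+|S_k|^{1/2}$. On $E_k$ we have $|\omega_k|\ge3t/(4a_k)$. Hence the
complement of $G_k$ has area at most $C_t(1+\ell_k^2)$. If $\ell_k$ were bounded along
a subsequence, (\ref{eq:gamma}) and (\ref{eq:good}) would give $D_*\le Ct$. For small
$t$ we therefore have $\ell_k\to\infty$.

Split $\bu_k=\bu_k'+\bu_k''$, where $\bu_k''$ is obtained by applying $\bK$ to the
restriction of $\omega_k$ to the complement of $G_k$. Then
$\|\bnabla\bu_k'\|_2\le C\sqrt t$, and $\|\bu_k''\|_4\le C_t\ell_k^{1/2}$ by the
Hardy-Littlewood-Sobolev inequality. We insert this in the factor $|\bu-\bar\bu|$ of
(\ref{eq:press}). For every $\bx$ and $r\ge\ell_k$ we obtain
\begin{equation}
\bigl|\bar p_k(\bx,r)+\tfrac12|\bw_k|^2\bigr|\le C\sqrt t+C_t(\ell_k/r)^{1/2}\,.
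\label{eq:ambient}
\end{equation}

Now let $\bx_k$ be arbitrary points. The functions $\bu_k(\bx_k+\ell_k\,\cdot)$ and
$p_k(\bx_k+\ell_k\,\cdot)$ are bounded in $H^1_{\mathrm{loc}}$. A subsequence
converges weakly to a bounded solution $(\bv,q)$ of the Euler equations, with
$\int|\bnabla\bv|^2\le D_*$. By (\ref{eq:gamma}), the rescaled $\gamma_k$ tend to zero
in measure. If $|\psi_k(\bx_k)|/\ell_k\to\infty$, the identity
$\omega_k=(H_k-\gamma_k)/\psi_k$ shows that $\bv$ is irrotational, hence constant. If
$\psi_k(\bx_k)/\ell_k$ is bounded, the limit satisfies $H=\omega\Psi$, and
$U^2\ge|\bw|^2-C\sqrt t$ by (\ref{eq:ambient}). For small $t$,
Lemma~\ref{lem:euler} and (\ref{eq:budget}) show again that $\bv$ is constant. In
both cases $q$ is a constant, and $q\le-\frac38|\bw|^2$ by (\ref{eq:ambient}).

Since the points $\bx_k$ were arbitrary, the function $(p_k+\frac13|\bw|^2)_+$
vanishes on all but a fraction $o(1)$ of every square $Q$ of side $\ell_k$, uniformly
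in $Q$. It is bounded below on $S_k$. The Sobolev and H\"older inequalities give
$|S_k\cap Q|\le o(\ell_k^2)\int_Q|\bnabla p_k|^2$. As $\bnabla p_k$ is bounded in
$L^2(\R^2)$, summing over a grid gives $|S_k|=o(\ell_k^2)$. Thus $a_k/\ell_k\to1$.

Finally choose $\bx_k\in E_k$ with $|\psi_k(\bx_k)|=a_k$. For a small $c>0$, the disk
$B(\bx_k,ca_k)$ lies outside $B_N$, and $|\psi_k|\ge a_k/2$ on it. By the maximum
principle, every circle around $\bx_k$ in this disk contains a point where
$|\omega_k|\ge3t/(4a_k)$, and thus $|H_k|\ge t/8$. But the rescaled $H_k$ tend weakly
in $H^1_{\mathrm{loc}}$ to $\omega\Psi=0$, so they tend to zero uniformly on suitably
chosen circles. This contradiction proves Proposition~\ref{prop:compact}.\qed

\section{Reduction to a problem in a disk}\label{sec:reduction}

From now on we assume that statement (i) is false. We measure lengths in units of
the radius $1/\eps$ of the vortex, put its center at the origin, and put the force at
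$\be_1$. Let $\bff_\eps(\bx)=\eps^{-2}\bff((\bx-\be_1)/\eps)$. If $\bu$ solves
(\ref{eq:nse}) with $\bg=\bff_\eps$, then $\bx\mapsto\bu(\be_1+\eps\bx)$ solves the
first two equations in (\ref{eq:ns}).

Fix a smooth, radial, non-increasing function $\zeta$, equal to $2$ for $r\le3/2$ and
to $0$ for $r\ge2$. For $(s,\sigma)\in\mathcal P$ set
\[
\bg=s\bff_\eps-\sigma\bnabla^\perp\zeta\,,\qquad
\bv=\bK\bigl(\sigma\zeta+2s\mathbf 1_{B_1}\bigr).
\]
The field $\bv$ is azimuthal, equals $(s+\sigma)\bx^\perp$ in $B_1$, and has speed at
least $\min(r,1/r)$. For $(s,\sigma)=(1,0)$ it is the Rankine vortex. The role of
$\sigma$ is to spin up the vortex before the force is switched off. For $b\ge10$ we
consider the problem
\begin{equation}
\bu\bcdot\bnabla\omega-\eps\Delta\omega=\eps\bnabla\bwedge\bg\ \text{ in }B_b\,,\qquad
\omega=0\ \text{ on }\partial B_b\,,\qquad\bu=\bW+\bK\omega\,,\label{eq:disk}
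\end{equation}
where $\omega$ is extended by zero and the constant $\bW$ is determined by
$\int_{B_{1/2}}\bu=\bzero$. A solution is smooth in $B_b$ and satisfies (\ref{eq:nse})
there, with a single-valued pressure. We call $(s,\sigma,b)$ admissible if
$(s,\sigma)\in\mathcal P$ and $b=10$, or if $(s,\sigma)=(1,0)$ and $b\ge10$. The
admissible parameters form a connected set.

Fix a small $\eta>0$, depending only on $\Sigma$ and $\zeta$. By
Proposition~\ref{prop:compact} there is $N\ge r_0$ such that every element of
$\mathcal K$ is within $\eta/2$ of its limit outside $B_N$. Let
$M=\Sigma+2\max_{\mathcal P}\|\bnabla\bv\|_{L^2(B_6)}$. For a solution of
(\ref{eq:disk}) define
\[
J=\int_{r>3}r^{1/4}\omega^2\,,\qquad
\Lambda=\max\Bigl\{\frac1\eta\sup_{B_6\setminus B(\be_1,N\eps)}|\bu-\bv|\,,\
\frac1M\|\bnabla\bu\|_{L^2(B_6)}\,,\ \frac J{\eps^{10}}\Bigr\}.
\]

\begin{prop}\label{prop:apriori}
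Consider a sequence of solutions of (\ref{eq:disk}) with admissible parameters,
$\eps\to0$ and $\Lambda\le1$. Then $\limsup\Lambda\le1/2$, and $\bu-\bv\to\bzero$
locally uniformly in $\R^2\setminus\{\be_1\}$. If $s=0$ along the sequence, the
convergence is uniform in $B_6$. If $(s,\sigma)=(1,0)$, then $\bW/\eps\to2\be_1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda$ be small, let $b_1\ge10$, and consider $\eps\in[\lambda/4,\lambda]$ and
admissible parameters with $b\le b_1$. Given $\omega\in L^2(B_{b_1})$, define $\bu$ as
in (\ref{eq:disk}), and let $T\omega$ solve the linear Dirichlet problem in $B_b$ with
this drift. Since $\|\bnabla T\omega\|_2\le\|\bg\|_2$, the map $T$ is compact. It is
jointly continuous in $\omega$ and the parameters. The set of all its fixed points is
compact, and $\Lambda$ is continuous on it by elliptic regularity. By
Proposition~\ref{prop:apriori}, no fixed point has $3/4<\Lambda\le1$. So the fixed
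points with $\Lambda\le1$ form an open and closed subset, and their index is the same
for all values of the parameters.

Take $s=0$, $\sigma=\Sigma$ and $b=10$. Then $T$ commutes with rotations. The set of
fixed points with $\Lambda\le1$ is invariant, because by
Proposition~\ref{prop:apriori} it does not change if the supremum in $\Lambda$ is
taken over all of $B_6$. On radial functions $T$ is the constant map with value
$\Sigma\zeta$, for which $\bu=\bv$ and $\Lambda\le1$. By (E) the index is one.

Now take $(s,\sigma,b)=(1,0,b_1)$. By the Leray-Schauder continuation theorem, there
is a connected set of solutions with $\Lambda\le1$ on which $\eps$ takes all values in
$[\lambda/4,\lambda]$. Since $|\bW|=(2+o(1))\eps$, one of them has $|\bW|=\lambda$.

Let $b_1\to\infty$ with $\lambda$ fixed. The vorticities are bounded in
$H^1_{\mathrm{loc}}$, and by the maximum principle also in $L^\infty$. The bound on $J$
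makes them bounded in $L^2$ and, by H\"older's inequality, in $L^{15/8}$. A subsequence
converges to a solution of (\ref{eq:nse}) in $\R^2$, with $\bg=\bff_\eps$ and
$\bu=\bW+\bK\omega$. It has $\bnabla\bu\in L^2$, and $\bK\omega\to\bzero$ at infinity.
Hence $\bu_\lambda(\bx)=\bu(\be_1+\eps\bx)$ solves (\ref{eq:ns}) with
$\bu_\infty=\bW$. The limits in Proposition~\ref{prop:apriori} are uniform in $b$, and
$\bc=-\be_1$. This gives (ii).
\end{proof}

\section{Proof of the a priori estimate}\label{sec:estimate}

We consider a sequence as in Proposition~\ref{prop:apriori}, omit its index, and pass
freely to subsequences. In particular $(s,\sigma)$ converges. Constants may depend on
$\bff$, $N$ and $M$, but not on $\eps$ or $b$. A quantity is called negligible if it
is $O(\eps^k)$ for every $k$.

By interior regularity at the scale $\eps$, $\bu$ is bounded in $B(\be_1,N\eps)$,
hence in $B_6$. We normalize $\psi(\be_1)=0$, so that $\psi=O(\eps)$ in that small
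disk. Outside it, $\partial_r\psi\ge c>0$ for $1/8\le r\le6$. The streamlines that
avoid the small disk are therefore closed graphs over $\theta$, within $C\eta$ of
circles. Cutoff functions of the form $\phi(\psi)$ are always restricted to $B_6$.

By (\ref{eq:cacc}), $\omega$ is bounded in $H^1(B_{11/2}\cap\{|\psi|>\rho\})$ for
each $\rho>0$, and $\eps\bnabla\omega$ is bounded in $L^2(B_{11/2})$. So $\bnabla H$
is bounded in $L^2(B_{11/2})$. Multiplying (\ref{eq:gradH}) by $\phi(\psi)\bu$ gives
\begin{equation}
\int\phi(\psi)\,\bnabla\psi\bcdot\bnabla(\omega-\sigma\zeta)=0\,,\label{eq:pb}
\end{equation}
whenever $\phi(\psi)$ has compact support in $B_6$ and vanishes on $B(\be_1,N\eps)$.

\subsection{The vorticity outside the vortex}

In the annulus $9/4\le r\le5$ there is no force, and $\omega$ is bounded in $H^1$. By
(\ref{eq:vort}) it is $O(\eps^{-1})$ in $H^2$. Interpolation gives
$\|\bnabla\bu\|_\infty\le C\eps^{-1/2}$ there.

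Let $S_0\subset S_1\subset S_2$ be nested annuli in this region, bounded by
streamlines at mutual distances of order one. Let $\hat\omega(\psi)$ be the average of
$\omega$ in $\theta$ along a streamline. Test (\ref{eq:vort}) with
$\phi(\psi)^2\omega$, and subtract (\ref{eq:pb}) written for $2\phi\phi'\hat\omega$.
Together with the Poincar\'e inequality along streamlines, this gives
\[
\|\bnabla\omega\|_{L^2(S_0)}\le C\|\omega-\hat\omega\|_{L^2(S_1)}
\le C\|\bu\bcdot\bnabla\omega\|_{L^2(S_1)}\,.
\]
Next test with $\phi(\psi)^2\,\bu\bcdot\bnabla\omega$. After an integration by parts,
the term containing $\bu\bcdot\bnabla|\bnabla\omega|^2$ drops out, and
\[
\|\bu\bcdot\bnabla\omega\|_{L^2(S_1)}^2\le
C\bigl(\eps\|\bnabla\bu\|_\infty+\eps^2\bigr)\|\bnabla\omega\|_{L^2(S_2)}^2\,.
\]
Thus we gain a factor $\eps^{1/4}$ each time the annulus is shrunk. Iterating,
$\bnabla\omega$ is negligible in $L^2$ near the circle $r=3$. All derivatives of
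$\omega$ are bounded by powers of $1/\eps$, so $\bnabla\omega$ is also negligible
uniformly on this circle.

The function $\omega$ has a zero on the circle. Otherwise $\partial_r\omega$ would have
a strict sign on $\partial B_b$ by Hopf's lemma, whereas its integral vanishes by
(\ref{eq:disk}). By the maximum principle,
\begin{equation}
\sup_{r\ge3}|\omega|\ \text{ is negligible.}\label{eq:sup}
\end{equation}
Since $J\le\eps^{10}$, it follows that, uniformly in $\R^2$,
\begin{equation}
\bu=\bW+\bK(\omega\mathbf 1_{B_3})+O(\eps^5)\,.\label{eq:rep}
\end{equation}

The circulation $\Gamma=\int_{B_3}\omega$ is bounded above and below by positive
constants. Test (\ref{eq:vort}) with $\bx$ and with $\frac12|\bx|^2$, cut off in
$3<r<4$. Using (\ref{eq:sym}), (\ref{eq:sup}) and (\ref{eq:rep}), we obtain the
balance of force and the balance of torque,
\begin{align}
\Gamma\bW&=4\pi s\eps\,\be_1+O(\eps^5)\,,\label{eq:lift}\\
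2\Gamma&=4\pi s+2\sigma\int\zeta-\frac1\eps\,\bW\bcdot\int_{B_3}\bx\,\omega+o(1)\,.
\label{eq:torque}
\end{align}

\subsection{The far field}

We show that $J$ is negligible. If $b\le\eps^{-3}$, this follows from (\ref{eq:sup}).
Otherwise $s=1$, and $|\bW|$ is comparable to $\eps$ by (\ref{eq:lift}). In this
subsection only, we rotate the axes, divide the velocity by $|\bW|$, and multiply
lengths by $|\bW|/\eps$. The viscosity becomes one, $J\le C\eps^8$, and (\ref{eq:sup})
persists. With $R=\eps^{-2}$, (\ref{eq:rep}) gives $|\bu-\be_1|\le1/100$ for $r\ge R/2$.
Write $\mathcal L=\bu\bcdot\bnabla-\Delta$, and let $\delta$ denote negligible
quantities. For $r\ge R/2$ we have $\mathcal L\omega=0$ and $\mathcal LH=-\omega^2$. On
$\partial B_b$, (\ref{eq:gradH}) gives $\partial_rH=0$.

The function $\mathrm e^{(2x_1-r)/10}$ is a supersolution for $\mathcal L$. Hence
$|\omega|\le\delta\min(1,\mathrm e^{(2x_1-r+3R)/10})$ for $r\ge R/2$. By local gradient
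estimates and (\ref{eq:gradH}), and with the normalization $H(-b,0)=0$,
\[
|\omega|+|\bnabla\omega|+|H|+|\bnabla H|\le\delta\,\mathrm e^{-r/2R}\qquad
\text{on }\{r\ge R\}\cap\bigl(\{\cos\theta\le\tfrac14\}\cup\{r\le2R\}\bigr).
\]
Let $h=\chi_1(\theta)\chi_2(r/R)H$. Here $\chi_1$ is $0$ for $\cos\theta\le\frac18$ and
$1$ for $\cos\theta\ge\frac14$, while $\chi_2$ is $0$ on $[0,1]$ and $1$ on
$[2,\infty)$. Then $\partial_rh=0$ on $\partial B_b$, we have $u_r\ge1/10$ on the
support of $h$, and
\[
\|\mathcal Lh\|_\infty\le\delta\,,\qquad A:=\int r^{1/4}|\mathcal Lh|\le J+\delta\,.
\]

Let $m(r)$ be the integral of $|h|$ over $\partial B_r$. Integrating
$\mathcal L|h|\le|\mathcal Lh|$ over $B_r$ gives $m/10-m'\le A$, and $m(b)\le10A$ by
the boundary condition. So $m\le10A$ everywhere. Local estimates then give
$\|h\|_\infty\le CA+\delta$. Let $E=\int r^{1/4}|\bnabla h|^2$. Nash's inequality on
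each circle, on which $h$ vanishes somewhere, and H\"older's inequality in $r$ give
\[
\int r^{-3/4}h^2\le CA^{4/3}\int_R^br^{-3/4}
\Bigl(\int_{\partial B_r}|\bnabla h|^2\Bigr)^{1/3}\rd r\le CA^{4/3}E^{1/3}\,.
\]
Multiply $\mathcal Lh$ by $r^{1/4}h$ and integrate. The boundary term has the good
sign because $u_r>0$. We find $E\le CA^{4/3}E^{1/3}+CA\|h\|_\infty$, hence
$E\le CJ^2+\delta$.

Testing $\mathcal L\omega=0$ with $r^{1/4}\chi_2^2\omega$ gives
$\int_{r>2R}r^{1/4}|\bnabla\omega|^2\le CJ/R+\delta$. Finally,
$|\omega|\le C(|\bnabla H|+|\bnabla\omega|)$ by (\ref{eq:gradH}). Altogether
$J\le C(J^2+J/R)+\delta$, and $J$ is negligible.

\subsection{The limiting flow}

We return to the variables of (\ref{eq:disk}). The stream functions converge locally
uniformly to a function $\Psi$, and the vorticities converge weakly in $L^2$ to
$\Omega=\Delta\Psi$, which is supported in $\overline{B_3}$. The convergence of the
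vorticities is strong, and weak in $H^1$, on compact subsets of
$B_5\cap\{\Psi\neq0\}$. By (\ref{eq:rep}) and (\ref{eq:lift}),
$\bnabla^\perp\Psi=\bK\Omega$. We claim that this field is $\bv$.

In the annulus $1/8<r<5$ we have $\partial_r\Psi\ge c$, so $(\theta,\Psi)$ are
bi-Lipschitz coordinates. In the limit, (\ref{eq:gradH}) says that $\Omega\bnabla\Psi$
is a gradient. Hence $\Omega=G(\Psi)$ there, for some function $G$. Let
$\Gamma(z)=\int_{\{\Psi<z\}}\Omega=\int_{\{\Psi=z\}}|\bnabla\Psi|$. Passing to the limit
in (\ref{eq:pb}) gives, for almost every level $z\neq0$ in this annulus,
\begin{equation}
G'(z)\,\Gamma(z)=\sigma\int_{\{\Psi=z\}}\bnabla\zeta\bcdot
\frac{\bnabla\Psi}{|\bnabla\Psi|}\le0\,.\label{eq:G}
\end{equation}
For $z>0$ the function $G$ is therefore Lipschitz and non-increasing. It vanishes for
large $z$, so it is non-negative. For $z<0$ it equals a constant $\Omega_0$.

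The vorticity has the same constant value near the center. This follows from
(\ref{eq:cacc}) applied to $\omega-\Omega_0$, with a cutoff $\phi(\psi)$ equal to one
on $B_{1/4}$ and supported in $B_{1/2}$. Since $\Gamma(0)>0$, we have $\Omega_0>0$.
Thus $\Delta\Psi=G(\Psi)\ge0$ in all of $\R^2$.

Let $A(z)$ be the area of $\{\Psi<z\}$. The Cauchy-Schwarz and isoperimetric
inequalities give $\Gamma A'\ge4\pi A$. Since $\Gamma'=GA'$, integration yields
\[
\Bigl(\int\Omega\Bigr)^2\ge8\pi\int GA\,\rd z=4\pi\int\Omega\,\bx\bcdot\bnabla\Psi\,.
\]
By (\ref{eq:sym}) this is an equality. So $\{\Psi<z\}$ is a disk for almost every
$z<0$ in the range of $\Psi$. Consequently $\{\Psi<0\}$ is a disk, and
$\bnabla^\perp\Psi$ is a rigid rotation about its center there. The condition
$\int_{B_{1/2}}\bu=\bzero$ puts this center at the origin, and the radius is one
because $\Psi(\be_1)=0$.

The difference $Z$ between $\Psi$ and any of its rotations vanishes in $B_1$ and
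satisfies $|\Delta Z|\le C|Z|$. By unique continuation, $\Psi$ is radial. Now
(\ref{eq:G}) shows that $\Omega-\sigma\zeta$ is a multiple of $\mathbf 1_{B_1}$. Since
$\bW=O(\eps)$ and $\int_{B_3}\bx\,\omega\to\bzero$, the balance (\ref{eq:torque}) shows
that the multiple is $2s$. This proves the claim.

In particular $\bu-\bv\to\bzero$ locally uniformly away from the unit circle. If
$(s,\sigma)=(1,0)$, then $\Gamma\to2\pi$ and (\ref{eq:lift}) gives $\bW/\eps\to2\be_1$.

\subsection{The edge of the vortex}

It remains to show that no energy concentrates on the unit circle, except at the
scale $\eps$ around $\be_1$. Let $\phi_0(\psi)$ be a cutoff equal to one for
$|\psi|\le1/20$ and supported in $|\psi|\le1/10$. Its support lies in the annulus
$3/4<r<5/4$. In this annulus the right-hand side of (\ref{eq:H}) is $O(\eps)$ in $L^1$.

Fix $\alpha>0$. There is a ray in the half-plane $x_1<0$ on which $\partial_rH$ is
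bounded in $L^2$ across the annulus. Subtract a constant from $H$, so that $H=0$ at
the point of this ray where $\psi=0$. Then $|H|<\alpha$ on the part of the ray where
$|\psi|\le2\rho$, for some small $\rho=\rho(\alpha)$. Testing (\ref{eq:H}) with
$\phi_0(\psi)$ times the truncation of $H$ at $\pm2\alpha$ gives
\begin{equation}
\int_{|\psi|\le\rho,\ |H|\le2\alpha}|\bnabla H|^2\le C\alpha\,.\label{eq:trunc}
\end{equation}

We next show that the set $X=\{|\psi|\le\rho,\ |H|>2\alpha\}$ is thin. Let
$\xi=\phi(\psi)\beta(H)$, with smooth factors taking values in $[0,1]$. We take $\phi$
equal to one on $[-\rho,\rho]$ and supported in $[-2\rho,2\rho]$, and $\beta$ equal to
zero on $[-\alpha,\alpha]$ and to one outside $[-2\alpha,2\alpha]$. Since $\bnabla H$ is
bounded in $L^2$, (\ref{eq:H}) gives
$\|\bu\bcdot\bnabla\xi-\eps\Delta\xi\|_1\le C_\alpha\eps$. Moreover $\xi$ vanishes near
the chosen ray. Integrating over the sector between this ray and any other one, we get
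\[
\int\bigl(u_\theta\,\xi-\eps r^{-1}\partial_\theta\xi\bigr)\,\rd r\le C_\alpha\eps
\qquad\text{for every }\theta\,.
\]
At an angle where $\int\xi\,\rd r/r$ is maximal, the second term integrates to zero.
Also $u_\theta\ge1/2$ outside $B(\be_1,N\eps)$, and $\bu$ is bounded inside. Hence $X$
meets every ray in a set of length at most $C_\alpha\eps$.

For $n\ge N$, let $\chi$ be $\phi_0(\psi)$ times a cutoff which vanishes on
$B(\be_1,n\eps)$ and equals one outside $B(\be_1,2n\eps)$. By (\ref{eq:cacc}),
\[
\eps\|\bnabla(\chi\omega)\|_2+\eps\|\chi\bnabla\omega\|_2\le C\bigl(\eps+n^{-1/2}\bigr).
\]
On $X$ we use $\sup_r|\chi\omega|^2\le2\int|\chi\omega||\partial_r(\chi\omega)|\,\rd r$
along each ray. On the rest of $\{|\psi|\le\rho\}$ we use
$|\omega|\le C(|\bnabla H|+\eps|\bnabla\omega|)$ and (\ref{eq:trunc}). This gives
\[
\limsup\int_{|\psi|\le\rho}\chi^2\omega^2\le C\alpha+C_\alpha n^{-1/2}\,.
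\]
Elsewhere the vorticity converges strongly, and $\alpha$ is arbitrary. Hence the limit
superior of $\|\omega-\Omega\|_{L^2(B_7\setminus B(\be_1,n\eps))}$ tends to zero as
$n\to\infty$.

Multiply the bounded field $\bu-\bv$ by a logarithmic cutoff between the distances
$n\eps$ and $n^2\eps$ from $\be_1$, and by a fixed cutoff in $6<r<7$. Estimating the
gradient of the product by its curl and its divergence, we obtain
\begin{equation}
\lim_{n\to\infty}\limsup\int_{B_6\setminus B(\be_1,n\eps)}|\bnabla(\bu-\bv)|^2=0\,.
\label{eq:neck}
\end{equation}
The means of $\bu$ over circles of fixed small radius converge to those of $\bv$. We
apply Lemma~\ref{lem:osc}, rescaled by $\eps$, to small annuli around $\be_1$, and to
small disks around the other points near the unit circle. By (\ref{eq:neck}),
\begin{equation}
\lim_{n\to\infty}\limsup\sup_{B_6\setminus B(\be_1,n\eps)}|\bu-\bv|=0\,.\label{eq:unif}
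\end{equation}

Finally, $\bu(\be_1+\eps\,\cdot)$ converges in $C^\infty_{\mathrm{loc}}$ to a solution
$\bU$ with force $s\bff$ and finite Dirichlet integral. By (\ref{eq:unif}) its limit
at infinity is $\bv(\be_1)=(s+\sigma)\be_2$. Hence $\bU\in\mathcal K$. By the choice of
$N$, $\bU$ is within $\eta/2$ of its limit outside $B_N$. With (\ref{eq:unif}), this
shows that the first entry of $\Lambda$ has limit superior at most $1/2$. By
(\ref{eq:neck}) and (\ref{eq:Sigma}), so has the second. The third tends to zero.

If $s=0$, then $\bU$ is constant by the energy equality, so the convergence is
uniform in all of $B_6$. This completes the proof of Proposition~\ref{prop:apriori},
and of Theorem~\ref{thm:main}.\qed

\section{Discussion of solutions}

The solutions in (ii) involve three scales. At distances of order one they converge,
along subsequences, to solutions of (\ref{eq:ns}) with $\bu_\infty=\bF/4\pi$. At
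distances of order $1/\lambda$ they are the Rankine vortex (\ref{eq:rankine}). By
(\ref{eq:rep}), the circulation gives way to the uniform stream only at distances of
order $1/\lambda^2$. The mirror image of the construction gives a second family, for
which $\bu_\infty/\lambda\to\bc$.

By (\ref{eq:neck}), the vortex dissipates the power $|\bF|^2/4\pi$ in the limit
$\lambda\to0$. This is exactly the work of the force $\bF$ at the velocity $\bF/4\pi$.
By (\ref{eq:sup}), the vorticity outside the vortex is smaller than any power of
$\lambda$. The net force therefore reaches infinity as a lift, and not as the
momentum of a jet. This is why the construction cannot reach $\lambda=0$: a finite
circulation exerts no lift in a fluid at rest.

The ratio $|\bF|/|\bu_\infty|=4\pi$ seen near the force is imposed by the balance of
torque. It is also the ratio at which the available energy (\ref{eq:budget}) reaches
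the constant $8\pi$ of Lemma~\ref{lem:euler}. The argument closes only because that
lemma holds with a margin $c_0>0$.

Corollary~\ref{cor:main} shows that no force makes the attainable velocities at
infinity stay away from zero. Two questions remain. The first is whether a flow that
vanishes at infinity can violate the energy equality as in (i). If it cannot, then
(ii) holds for every force with $\bF\neq\bzero$. The second is whether the value
$\bu_\infty=\bzero$ is always attained. By the above, a solution with this limit
cannot be obtained by letting $\lambda$ tend to zero in (ii).

\end{document}
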